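\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Stable ergodicity without partial hyperbolicity]{Stably ergodic diffeomorphisms on 3-manifolds without partial hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stably ergodic volume preserving diffeomorphisms on closed $3$-manifolds that carry no partially hyperbolic diffeomorphism. For given orders of the singular fibers and an orientable base of large genus, they exist on every orientable Seifert manifold with a foliation transverse to the fibers. For circle bundles this is the whole Milnor--Wood range. We also obtain examples on graph manifolds and on manifolds with arbitrary fibered pieces, once enough handles are added to the bases of the Seifert pieces.
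\end{abstract}
\maketitle

\section{Introduction}

Let $m$ be a smooth volume on a closed connected manifold $M$, and let $\diff^r_m(M)$ be the group of $C^r$-diffeomorphisms preserving it. An element of $\diff^1_m(M)$ is \emph{stably ergodic} if all elements of $\diff^2_m(M)$ in some $C^1$-neighborhood of it are ergodic. By Moser's theorem \cite{Mo}, the existence of such a diffeomorphism does not depend on $m$. Which $3$-manifolds have one? See \cite[Question 1]{Po}.

The main source of examples is partial hyperbolicity. We call $f$ \emph{partially hyperbolic} if it has a dominated splitting $TM=E^{uu}\oplus E^c\oplus E^{ss}$ with $E^{uu}\neq0$ uniformly expanded and $E^{ss}\neq0$ uniformly contracted. Grayson, Pugh and Shub \cite{GPS} found the first non-Anosov stably ergodic diffeomorphism in this class, and stable ergodicity is now known to be $C^1$-dense in it \cite{ACW}. Tahzibi \cite{Ta} gave the first examples outside it, on tori.

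N\'u\~nez, Obata and Rodriguez Hertz \cite{NOR} proved that every volume preserving partially hyperbolic diffeomorphism of a $3$-manifold is isotopic to a stably ergodic diffeomorphism that is not partially hyperbolic. Recently Rodriguez Hertz \cite{RH} announced that stable ergodicity is $C^1$-dense among all volume preserving diffeomorphisms with a dominated splitting. Both results start from a given dominated splitting, so neither produces a new manifold. As far as we know, every stably ergodic diffeomorphism of a $3$-manifold in the literature is isotopic to a partially hyperbolic one.

This is a strong restriction. By work of Hammerlindl, Potrie and Shannon \cite{HPS,HP}, an oriented circle bundle with Euler number $e$ over an oriented surface of genus $g\geq2$ carries a partially hyperbolic diffeomorphism only if $e$ divides $2g-2$. We show that one can do without the partially hyperbolic diffeomorphism assumed in \cite{NOR}.

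\begin{maintheorem}\label{thm.seifert}
Given integers $p_1,\dots,p_r\geq1$, there is $g_0$ with the following property. Let $M$ be a closed orientable Seifert manifold whose base is orientable, has genus $g\geq g_0$, and has cone points of orders $p_1,\dots,p_r$. If $M$ has a foliation transverse to the fibers, then it carries a $C^\infty$ stably ergodic diffeomorphism that is not partially hyperbolic.

In particular, for large $g$ this holds for every oriented circle bundle with $|e|\leq 2g-2$.
\end{maintheorem}

The construction is not confined to Seifert manifolds. By a \emph{fibered manifold} we mean a compact orientable $3$-manifold $N$, each component of which has nonempty boundary, together with a fibration $y:N\to\R/\Z$. Its fibers are called \emph{pages}. The \emph{degree} of a loop in $N$ is the degree of its image under $y$.

\begin{maintheorem}\label{thm.general}
Let $M=N\cup(\Sigma\times S^1)$ be a closed connected orientable manifold, glued along the boundary, where $N$ is fibered and $\Sigma$ is a compact orientable surface, possibly disconnected. Suppose that the circles $\{z\}\times S^1$, $z\in\partial\Sigma$, have positive degree. Then there is $g_0$ such that, after adding any number $\geq g_0$ of handles to each component of $\Sigma$, the manifold carries a $C^\infty$ stably ergodic diffeomorphism that is not partially hyperbolic.
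\end{maintheorem}

Both theorems follow from a gluing result. A \emph{marking} of a fibered manifold is a choice, for each boundary torus, of a basis $(K,F)$ of its first homology in which both classes have positive degree. If $\Sigma$ is a compact oriented surface, each boundary torus of the unit tangent bundle $T^1\Sigma$ also has a basis $(K,F)$. Here $F$ is the counterclockwise fiber, and $K$ is the unit normal along the boundary circle, traversed counterclockwise around the hole.

\begin{maintheorem}\label{thm.gluing}
For every marked fibered manifold $N$ there is $g_1$ with the following property. Let $M=N\cup T^1\Sigma$ be closed, connected and orientable, glued so that the bases match. If all components of $\Sigma$ have genus at least $g_1$, then $M$ carries a $C^\infty$ stably ergodic diffeomorphism that is not partially hyperbolic.
\end{maintheorem}

We put a divergence-free flow on $N$ whose only recurrence is a finite set of saddles, and connect it to a geodesic flow. Crossing $N$ destroys the transversality between the unstable and weak stable directions, but only for geodesics that leave towards certain small arcs at infinity. We restore it by slowly twisting the surface along curves facing these arcs and adjusting the times at which the orbits reach them. Large genus makes the returns to $N$ rare.

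Combining Dehn twists with geodesic flows is an idea of \cite{BGP,BGHP}. The adjustment of times was suggested by Giroux's flexibility argument for convex surfaces \cite{Gi}. We do not use \cite{RH}.

Section \ref{s.prelim} collects the tools, and Section \ref{s.block} constructs the flow on $N$. Theorem \ref{thm.gluing} is proved in Section \ref{s.gluing}, and Theorems \ref{thm.seifert} and \ref{thm.general} in Section \ref{s.main}. Section \ref{s.final} contains examples and says what we leave open.

\section{Preliminaries}\label{s.prelim}

An invariant splitting $TM=E^{uu}\oplus E^{cs}$ with $\dim E^{uu}=1$ is \emph{dominated} if there are $C>0$ and $\lambda<1$ such that $\|Df^n|_{E^{cs}_x}\|\leq C\lambda^n\|Df^n|_{E^{uu}_x}\|$ for all $x$ and $n\geq0$. Such a splitting is continuous and persists under $C^1$-perturbations \cite[Appendix B]{BDV}. If $f$ preserves volume, $E^{uu}$ is uniformly expanded. It is then tangent to an invariant foliation, whose leaves we call \emph{unstable leaves}.

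\begin{lemma}\label{l.quotient}
Let $\ell$ be a $Df$-invariant line field, not assumed continuous. Suppose that $\|Df^n|_{T_xM/\ell_x}\|\leq C\lambda^n\|Df^n|_{\ell_x}\|$ for all $x$ and $n\geq 0$, with $\lambda<1$. Then $f$ has a dominated splitting with $E^{uu}=\ell$.
\end{lemma}

\begin{proof}
In the splitting $\ell\oplus\ell^\perp$ write $Df(f^nx)=\left(\begin{smallmatrix}a_n&b_n\\0&Q_n\end{smallmatrix}\right)$. The graph of $-\sum_{n\geq0}(a_0\cdots a_n)^{-1}b_nQ_{n-1}\cdots Q_0$ is an invariant plane field. Its angle with $\ell$ is bounded below, so the norm of $Df^n$ on it is comparable to the norm on the quotient.
\end{proof}

\begin{theorem}\label{t.generic}
Let $\dim M=3$. For $h$ in a residual subset of $\diff^1_m(M)$:
\begin{enumerate}
\item \cite{BC} $M$ is the homoclinic class of every hyperbolic periodic orbit; in particular, hyperbolic fixed points have dense unstable manifolds.
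\item \cite{NR} If $h$ has a minimal expanding invariant foliation, then it is stably ergodic, and in fact stably Bernoulli.
\end{enumerate}
\end{theorem}

We combine this with the usual argument for minimality, as in \cite{BDU}.

\begin{lemma}\label{l.criterion}
Let $\dim M=3$, and let $f\in\diff^1_m(M)$ have a dominated splitting $E^{uu}\oplus E^{cs}$. Suppose that every unstable leaf meets $\bigcup_jW^s(q_j)$, where the $q_j$ are finitely many hyperbolic fixed points of stable index $2$. Then $C^\infty$ stably ergodic diffeomorphisms are dense in a neighborhood of $f$.
\end{lemma}

\begin{proof}
The intersections are transverse. By compactness, for $h$ near $f$ every unstable leaf meets a fixed compact part of $\bigcup_jW^s(q_j,h)$. Apply this to $h^{-n}(\gamma)$, where $\gamma$ is any unstable leaf, and let $n\to\infty$. We find that $\overline\gamma$ contains the continuation of some $q_j$, and hence its unstable manifold. By Theorem \ref{t.generic}, a generic such $h$ has a minimal unstable foliation and is stably ergodic. Stable ergodicity is open, and $\diff^\infty_m(M)$ is dense in $\diff^1_m(M)$ \cite{Av}.
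\end{proof}

\subsection*{Hyperbolic cones}
Write the elements of $T^1\Hy^2=\mathrm{PSL}(2,\R)$ as
\[
\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}
\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad\theta\in\R/\pi\Z .
\]
The geodesic vector field is $X=\partial_t$ and the Liouville volume is $dt\,dx\,d\theta$. The forward endpoint of a vector is $\theta$, so the weak stable bundle is $\ker d\theta$. We orient $\Hy^2$ so that $\theta$ increases counterclockwise. The second column of the matrix is constant on unstable horocycles, which are therefore tangent to
\[
U=\bar U+2x\,\partial_t,\qquad\text{where}\quad \bar U=\partial_\theta+(1+x^2)\partial_x .
\]
We call the orbits $x=\tan(\theta-\theta_0)$ of $\bar U$ \emph{tracks}. The circle $\{x=t=0\}$ is the fiber over a point $o$. Rotations about $o$ translate $\theta$ and preserve $x$ and $t$.

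Let $\Hy_\kappa$ be the complete hyperbolic cone with apex $o$ and angle $2\pi\kappa$. By rotational invariance, $x$, $t$ and $d\theta$ are well defined on $T^1(\Hy_\kappa\setminus\{o\})$. Put $B=\{|x|\leq b,\ |t|\leq1\}$. The torus $\partial B$ consists of two \emph{sides} $x=\pm b$, an \emph{entrance} $t=-1$ and an \emph{exit} $t=1$. The last two are annuli $[-b,b]\times\R/\pi\kappa\Z$ with area $\omega=dx\,d\theta$.

Up to isotopy, removing $B$ amounts to removing the vectors based in a disc around $o$. So $\partial B$ has a basis $(K,F)$ as in the introduction, and
\begin{equation}\label{e.periods}
\int_Kd\theta=\pi\kappa,\qquad\int_Fd\theta=\pi .
\end{equation}

\subsection*{Arc systems}
Let $O$ be a compact connected orientable surface with boundary. Suppose that each boundary circle is divided into intervals in the repeating pattern entrance, side, exit, side. By an \emph{arc} we mean a properly embedded arc whose endpoints, or \emph{feet}, are interior to entrance intervals. An \emph{arc system} is a finite set of disjoint arcs cutting $O$ into discs, each of which contains exactly one exit interval. For example, $O$ is obtained from a collar of the entrance by attaching $1$-handles, and their cores form an arc system.

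A \emph{move} adds to an arc system an arc disjoint from it, and then removes an arc, possibly the same one, so that the result is an arc system. The added arc cuts off a disc $\Delta$ with no exit interval, the \emph{pocket} of the move. Any arc with $\Delta$ on exactly one of its sides may be removed. The next lemma is a form of Hatcher's surgery argument \cite{Ha}.

\begin{lemma}\label{l.arcs}
Two transverse arc systems $\mathcal A,\mathcal B$ with distinct feet are joined by finitely many moves, using only feet close to those of $\mathcal A\cup\mathcal B$.
\end{lemma}

\begin{proof}
If they intersect, follow an arc of $\mathcal B$ from a foot to its first intersection with an arc $a\in\mathcal A$. This segment cuts a disc of $O\setminus\mathcal A$ into a part $E_1$ containing the exit interval and a part $E_2$. Let $a_i\subset E_i$ run beside the segment and then beside one half of $a$. A move replaces $a$ by $a_2$ if the opposite side of $a$ lies on $E_2$, and by $a_1$ otherwise. This reduces the number of intersections.

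When no crossings remain, add an arc of $\mathcal B\setminus\mathcal A$. Some arc of $\mathcal A\setminus\mathcal B$ has the pocket on exactly one side, since otherwise a component of $O\setminus\mathcal B$ would have no exit interval. Remove that arc and repeat.
\end{proof}

\section{A flow on a fibered manifold}\label{s.block}

Let $N$ be a marked fibered manifold. For each boundary torus put $\kappa=\deg K/\deg F$. By \eqref{e.periods}, we can identify the torus with the corresponding $\partial B$ so that the bases match and $dy$ is a positive constant multiple of $d\theta$. Let $A^-$ be the union of the entrances and $A^+$ the union of the exits. Along a surface transverse to a vector field $Y$ we write vectors as $v=\bar v+\tau Y$, with $\bar v$ tangent to the surface.

An invariant line field $\ell$ along an orbit segment of a flow $\phi$ is \emph{$C$-dominant} if, on every subsegment, of duration $T$ say,
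\[
\|D\phi_T|_{TM/\ell}\|\leq Ce^{-T/2}\|D\phi_T|_\ell\| .
\]

\begin{proposition}\label{p.block}
For some $b$, the field $X$ and the Liouville volume outside the sets $B$ extend smoothly over $N$ to a vector field $Y$ and an invariant volume. Moreover, there are
\begin{itemize}
\item constants $C,\eta>0$;
\item finitely many short disjoint closed intervals $I_i$ in the $\theta$-circles, called \emph{windows}, with signs $\sigma_i=\pm1$;
\item a smooth map $\vartheta$ from each exit annulus to its $\theta$-circle;
\item a continuous unit vector field $V=\bar V+\tau_V\partial_t$ along $A^+$;
\end{itemize}
such that the following hold.
\begin{enumerate}
\item $Y$ has finitely many zeros, with eigenvalues $(2,1,-3)$ (type $p$) or $(2,-1,-1)$ (type $q$), and it is linear and diagonal near them. Both types occur. Every half-orbit contained in $N$ converges to a zero.
\item A line at a point of $A^-$ making an angle $\delta\leq\eta$ with $U$ is $C$-dominant while its orbit is in $N$. If it reaches $A^+$, its angle with $V$ there is at most $C\delta$. An orbit that stays in $N$ in the past carries a line which is $C$-dominant in $N$, and is spanned by $V$ if the orbit reaches $A^+$.
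\item $\vartheta=\theta$ outside a compact subset of the interior of the strips $\{\theta\in I_i\}$, and $\vartheta$ maps each strip into its window.
\item $d\vartheta(\bar V)>0$ except at finitely many points. Each of these is interior to a strip $\{\theta\in I_i\}$ and satisfies $\bar V=0$, $d\vartheta=0$ and $\sigma_i\tau_V>0$.
\item A curve crossing an entrance annulus from side to side, at an angle at most $\eta$ with $\bar U$, meets the stable manifold of a zero of type $q$.
\end{enumerate}
\end{proposition}

We treat each component of $N$ separately. Lifting $y$ to a finite cover of the circle, we may assume that the pages are connected. We begin with $b=3$.

\subsection*{Step 1: a loop of arc systems}
We construct levels $y_1<\dots<y_{2k}$, in cyclic order, and a family of arcs in the pages. An arc is added at each odd level and one is removed at the next even level, and together these make a move. Outside the intervals $[y_{2j-1},y_{2j}]$ the arcs form an arc system. During its lifetime each arc moves smoothly, with its feet following tracks. It thus sweeps out a rectangle in $N$ with two edges on $A^-$, which we call \emph{slits}.

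Divide $\R/\Z$ into many intervals, over each of which $\theta$ varies by at most $1/10$. Over each of them, $A^-$ is a finite union of rectangles, which we call \emph{sheets}. Fix a small $\delta>0$. Over each interval take an arc system whose feet on each sheet follow tracks $\delta$-close to the track through $x=0$ at the middle level.

We make some exceptions, which will serve to balance areas. Fix a boundary torus $T_0$, and reserve one interval for each other boundary torus $T$. In a page, choose an arc $a$ from the entrance of $T_0$ to that of $T$, and a simple path from the exit of $T_0$ to that of $T$ crossing $a$ once. Complete $a$ to an arc system whose other arcs miss this path. The two sides of $a$ then face exits on $T_0$ and on $T$. Over the reserved interval make a single \emph{wide move}, lasting nearly the whole interval, which replaces $a$ by a parallel copy $a'$. On the two sheets that meet its pocket, put the feet on one side of the pocket $\delta$-close to the track through $x=0$, and the others $\delta$-close to the track through $x=1/2$. Treat the remaining sheets as before.

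At the common endpoint of two intervals, join the two arc systems, taken in general position, by Lemma \ref{l.arcs}. Perform these moves one after another over an interval of levels of length less than $\delta$, short enough that disjoint arcs stay disjoint. So far all slits lie in $|x|<1$.

The part $1<x<2$ of any track spans a $\theta$-interval longer than $3/10$. It therefore passes a level at which no move is in progress. Near such a level we can add and then remove a small arc parallel to the entrance, with its feet on either side of the track. By compactness, finitely many such \emph{trivial moves}, at distinct levels, ensure that
\begin{equation}\label{e.cover}
\text{every track passes strictly between the two slits of a trivial move.}
\end{equation}

\subsection*{Step 2: conservative handles}
In $\R^3$ put $\varrho=(u^4+z^2)^{1/4}$ and $r=(u^2+w^2)^{1/2}$. For small $\mu>0$ consider the divergence-free models
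\begin{align*}
Y_p&=u\partial_u-3w\partial_w+2z\partial_z&&\text{on }\{|w|\leq1,\ \varrho\leq1,\ |w|\varrho^3<\mu\},\\
Y_q&=-u\partial_u-w\partial_w+2z\partial_z&&\text{on }\{r\leq1,\ |z|\leq1,\ |z|r^2<\mu\}.
\end{align*}
The first is entered through two discs $w=\pm1$ and left through an annulus $\varrho=1$. The second is entered through an annulus $r=1$ and left through two discs $z=\pm1$.

We attach them as in \cite[\S3]{Mi}. Let $(S,\omega)$ be a compact surface with an area form. Embed the entrance of a model in its interior so that the flux corresponds to $\omega$. Let $Z\subset S$ be the pair of centers, or the core circle. Choose a smooth function $T>0$ on $S\setminus Z$ that equals the transit time of the model on the embedded entrance and equals $1$ near $\partial S$. Glue the model, along the common orbits, to
\[
\{(s,t):s\in S\setminus Z,\ 0\leq t\leq T(s)\},
\]
with vector field $\partial_t$ and volume $\omega\,dt$. The result is a conservative flow on $S\times[0,1]$ with a $1$-handle or a $2$-handle attached. The flux gives an area form on its exit surface, with the same total area. Several handles can be attached at once.

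\subsection*{Step 3: the zeros of type $p$}
Consider an arc with lifetime $[c-h,c+h]$. Surround its two slits by thin flow boxes of $\bar U$, covering the levels $|y-c|\leq h'$ with $h'$ slightly larger than $h$. Take all the boxes disjoint and of total area less than $\delta$. Take them so thin that in \eqref{e.cover} the tracks pass strictly between the boxes.

In each box choose coordinates $(u,z)$, centered at the point of the slit at level $c$, such that $\omega=3\,du\,dz$ and $\bar U$ is a positive multiple of $\partial_z$. Choose the signs so that the two halves $u>0$ lie on the same side of the rectangle swept out by the arc. Attach the model $Y_p$ using these coordinates. Doing this for all arcs gives a flow from $A^-$ to a surface $S_1$.

Away from $\varrho=0$, the model has the first integral
\[
\tilde y=c+hz\varrho^{-2}+w^2z\varrho^4,\qquad\text{with}\quad
\partial_z\tilde y=hu^4\varrho^{-6}+w^2(u^4+3z^2).
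\]
In each box replace $y$ by a function $\hat y$ that is smooth with $\partial_z\hat y>0$ off the center, equals $\tilde y|_{w=\pm1}$ near the center, and equals $y$ near the boundary. To construct it, note that $|\tilde y-c|<h'$ near the center. So for small $|u|$ we can extend $\tilde y$ monotonically in $z$ to agree with $y$ at the top and bottom. Then interpolate with $y$ using a cutoff function of $u$. Take $\mu$ small enough that $\hat y=\tilde y$ on the entrance of the model.

Transported by the flow, $\hat y$ extends smoothly to $S_1$, because it equals $c+z(h+w^2)$ on the annulus $\varrho=1$.

Transport $U$ by the derivative of the flow and normalize it, obtaining a field $V$ along $S_1$. At the entrance of the model, $U$ is a positive multiple of $\partial_z+\tau Y_p$ with $\tau$ bounded. After time $T$ it is a positive multiple of $\partial_z+e^{-2T}\tau Y_p$. Hence $V$ extends continuously to the circle $w=0$, in the direction $\partial_z$.

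The formula for $\partial_z\tilde y$ now shows that $d\hat y(\bar V)>0$ on $S_1$, except at the points $u=w=0$, $z=\pm1$. At these points $d\hat y=0$, $\hat y=c\pm h$, and $V$ is a positive multiple of $\pm Y_p$. Thus $V$ points along the flow at the exceptional points of even level, and against it at those of odd level.

Finally we describe the level sets. A level of $\hat y$ outside $[c-h,c+h]$ that enters the box crosses it from side to side. A level inside $(c-h,c+h)$ meets each segment $u=\text{const}\neq0$ once, misses $u=0$, and tends to the center from both sides. In $S_1$ each of these halves continues across the annulus into the half with the same sign of $u$ in the other box. So a regular level of $\hat y$ on $S_1$ is obtained from the entrance intervals of the page by surgery along the arcs alive at that level.

\subsection*{Step 4: the zeros of type $q$}
For levels in $(y_{2j-1},y_{2j})$ there is exactly one closed level curve, corresponding to the boundary of the pocket. These curves fill an open annulus in $S_1$. No other regular level has a closed component.

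Choose one of these curves, at a level $c_j$, and attach $Y_q$ along it, with $z$ having the sign of $\hat y-c_j$. On the curve, and hence on the entrance of the model if $\mu$ is small, $dz(V)>0$. Doing this for all $j$ gives a flow from $S_1$ to a surface $S_2$, in which each open annulus has become two open discs, a lower and an upper \emph{cap}.

Transport $V$ and $\hat y$ to $S_2$. The field $V$ extends continuously to the centers of the caps, in the direction $\partial_z$. It points along the flow in the upper cap and against it in the lower one.

Take small disjoint intervals around the $y_i$. Their preimages in the $\theta$-circles are the windows, and those over $y_i$ get the sign $(-1)^i$. On the lower cap, compose $\hat y$ with a smooth increasing function that is the identity near $y_{2j-1}$ and maps $[y_{2j-1},c_j]$ into the interior of the chosen interval. Take it flat at $c_j$, with positive derivative elsewhere. Do the same on the upper cap with $y_{2j}$.

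The new $\hat y$ is smooth and flat at the centers. Indeed, the old $|\hat y-c_j|$ is comparable to $r^2$, and its derivatives grow at most polynomially in $1/r$. Now $\hat y$ and $V$ satisfy the conditions in (4), and all closed level curves lie at levels interior to the windows.

An orbit going from $A^-$ to $S_2$ visits at most one model of each type, and spends a bounded time outside them. The same is true of orbits that begin or end at a zero. This gives (1). Inside the models the slopes $v_u/v_z$ and $v_w/v_z$ are multiplied by $e^{-t}$, $e^{-3t}$ or $e^{-5t}$ in time $t$, and the transported field enters each model with bounded slopes. This gives (2), where we use $\partial_z$ for orbits that come from a zero. The attaching curves lie in the stable manifolds of the zeros of type $q$. So \eqref{e.cover} gives (5), for any $b\geq3$ and for $\eta$ small depending on $b$.

\subsection*{Step 5: the topology}
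Enlarge the attaching discs of the $1$-handles to the flow boxes. This identifies the first cobordism with a regular neighborhood in $N$ of the union of $A^-$ and the rectangles. By the end of Step 3, the regular levels in $S_1$ correspond to the traces of the pages on the frontier of this neighborhood. The $2$-handles are then neighborhoods of the pockets $\Delta_j$ in the pages $y=c_j$.

Cut $N$ along the rectangles and these discs. The regions of the pages that contain an exit interval form a collar of $A^+$. What remains are the balls $\Delta_j\times[y_{2j-1},c_j]$ and $\Delta_j\times[c_j,y_{2j}]$. Each is attached to the collar along a single disc, so the union is again a collar.

Hence the manifold we have built is $N$, with the given entrance and sides, and $S_2$ is identified with $A^+$. At a level where no move is in progress, the level arcs of $\hat y$ are isotopic, relative to their endpoints, to those of $y$. On each exit annulus we can therefore lift $\hat y$ to a map $\vartheta$ into the $\theta$-circle that equals $\theta$ near both boundary circles.

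\subsection*{Step 6: the areas}
We first give each component of $S_2$ the right total area. Apart from the pockets of wide moves and a set of area $O(\delta)$, the points of each entrance annulus flow to the exit of the same torus. Indeed, the parts of a sheet beyond the outermost feet do so, and trivial moves do not change the destination.

Fix $T\neq T_0$. The pocket of its wide move takes area $P$ from the entrance of $T$ and area $P_0$ from that of $T_0$, both bounded below independently of $\delta$. One of its caps lies in the exit of $T$ and the other in the exit of $T_0$. As $c_j$ varies, the area of the former runs continuously from $0$ to $P+P_0+O(\delta)$. The value we need is $P+O(\delta)$, so it is attained if $\delta$ is small. This choice affects no other torus. Once it is made for every $T\neq T_0$, conservation of flux gives the right area for $T_0$.

Next we correct the distribution of area among the levels of one exit annulus. Let $\Omega$ be a small neighborhood of the closure of the complement of the windows. Since the total area is right, there is a smooth periodic function $\xi$ such that
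\[
\operatorname{area}\{\theta_1\leq\vartheta\leq\theta_2\}+\xi(\theta_2)-\xi(\theta_1)=6(\theta_2-\theta_1)\qquad(\theta_1,\theta_2\in\Omega).
\]
Let $\chi_0$ be a bump function supported in $(3,6)$ with integral $1$, and put $\chi(x)=n^{-1}\sum_{i=1}^n2^{-i}\chi_0(2^{-i}x)$. Then $\int\chi=1$, while $|\chi|$ and $(1+x^2)|\chi'|$ are $O(1/n)$.

Enlarge $b$ beyond the support of $\chi$, extending the flow as a product. On the added region redefine $\vartheta$ by $\theta=\vartheta+\chi(x)\xi(\vartheta)$. There
\[
\omega=(1+\chi\xi')\,dx\,d\vartheta,\qquad(1+\chi\xi')\,d\vartheta(\bar U)=1-(1+x^2)\chi'\xi .
\]
For large $n$ the inequality $d\vartheta(\bar V)>0$ persists. The area between two levels $\theta_1,\theta_2\in\Omega$ is now $2b(\theta_2-\theta_1)$.

Over $\Omega$ each level of $\vartheta$ is a single arc. Define a coordinate $x$ on these arcs by $\omega=dx\,d\vartheta$, with $x=-b$ on the left boundary. The map $(x,\vartheta)$ to the standard annulus preserves area and is the identity near both boundary circles. Over each window there remains a disc of the correct area. By Moser's theorem, after shrinking $\Omega$ slightly, the map extends to an area preserving diffeomorphism.

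We use these diffeomorphisms to identify $S_2$ with $A^+$. This identification is isotopic, relative to the boundary, to that of Step 5, since both send a level arc to the same isotopy class. The flow and the volume now fit with $X$ and the Liouville volume, and (3) holds. This proves Proposition \ref{p.block}. \qed

\section{Proof of Theorem \ref{thm.gluing}}\label{s.gluing}

Fix the data of Proposition \ref{p.block}. We will choose constants $D$, $\eps$ and $R$, in this order.

\subsection*{Step 1: twisting the cones}
Each $\theta$-circle is the circle at infinity of a cone $\Hy_\kappa$. Choose hyperbolic half-planes $H_i$ with disjoint closures, missing the apex, whose arcs at infinity contain the windows $I_i$ in their interiors. Let $d_i$ be the distance to $\partial H_i$ on $H_i$.

Let $J_i$ be the vector field on $T^1H_i$ that generates unit speed translation along $\partial H_i$. For vectors with endpoint near $I_i$ we have $d\theta(J_i)=a(\theta)$, where $a$ is smooth and does not vanish. Choose the direction of translation so that $a$ has the sign $\sigma_i$.

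Fix $D>1$ such that $B$ misses the sets $\{d_i\geq D\}$. Let $\rho$ be a smooth function equal to $0$ on $(-\infty,D]$ and to $1$ on $[D+1,\infty)$. Put
\[
X_\eps=X+\eps\sum_i\rho(d_i)J_i ,
\]
and let $\Phi$ be its flow. Since $J_i$ preserves $d_i$ and the volume, $X_\eps$ is divergence-free.

An orbit leaving $A^+$ never returns to $B$. It follows a geodesic, along which $t$ increases, until it enters some set $\{d_i\geq D\}$. From then on $d_i$ increases, because it evolves exactly as it does under the geodesic flow.

Use the left invariant frame $(e_u,X,e_s)$, with $e_u$ parallel to $U$. It commutes with $J_i$, so the variational equation of $X_\eps$ is
\[
\dot v=\diag(1,0,-1)\,v+\eps\sum_id(\rho\circ d_i)(v)\,J_i .
\]
The last term is $O(\eps|v|)$, because $J_i$ is bounded where $\rho'(d_i)\neq0$. Define the \emph{slope} $\varsigma$ of $v$ as the norm of its $(X,e_s)$-component divided by that of its $e_u$-component. Then $\dot\varsigma\leq-\varsigma+O(\eps)(1+\varsigma)^2$. Hence there is $C_0$ such that, for small $\eps$, the cone field $\C=\{\varsigma\leq C_0\eps\}$ has the following properties.
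\begin{enumerate}
\item[(a)] It is forward invariant, and its lines are $2$-dominant. Indeed, they grow at rate $1-O(\eps)$, and the quotients grow at rate at most $O(\eps)$.
\item[(b)] Given $\varsigma_0$, if $\eps$ is small enough then every line of slope at most $\varsigma_0$ enters $\C$ in bounded time.
\end{enumerate}

\subsection*{Step 2: the delay}
Define a function on $A^+$ by
\[
G=\int_\vartheta^\theta\frac{ds}{a(s)}
\]
on the strips $\{\theta\in I_i\}$, and by $G=0$ elsewhere. By (3) it is smooth and supported in the interior of the strips. On the strips,
\begin{equation}\label{e.G}
d\theta-a(\theta)\,dG=\frac{a(\theta)}{a(\vartheta)}\,d\vartheta,\qquad\frac{a(\theta)}{a(\vartheta)}>0 .
\end{equation}

The points $\Phi_t(z)$, with $z\in A^+$ and $t>0$, form an embedded flow box. On it, divide $X_\eps$ by $1+\psi(t)G(z)/\eps$ and multiply the volume by the same factor. Here $\psi$ has compact support in $(0,\infty)$ and integral $1$, and is so small that the factor is positive. Together with the flow on $N$, this gives a conservative vector field, still called $Y$, on the union of $N$ and the exteriors of the sets $B$.

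The orbit of $z$ has been delayed by $G(z)/\eps$. So, once the delay is over, the image of a vector $v=\bar v+\tau\partial_t$ at $z$ is the image under $D\Phi$ of
\[
v^\sharp=\bar v+\big(\tau-\eps^{-1}dG(\bar v)\big)\partial_t .
\]

\begin{lemma}\label{l.recover}
For small $\eps$ there is $T_1$ with the following property. If a line of $\C$ at a point of $A^-$ is carried to $A^+$, then at time $T_1$ after its exit the delay is over and the line lies in $\C$.
\end{lemma}

\begin{proof}
By (2), at the exit the line is spanned by a vector $v$ with $|v-V|\leq C'\eps$, where $C'$ does not depend on $\eps$. We prove the conclusion for this whole compact set of vectors.

Outside the interior of the strips, $d\theta(V)$ is bounded below by a positive constant and $G$ vanishes nearby. There the conclusion follows from (b).

Now consider a strip $\{\theta\in I_i\}$. The geodesics leaving it converge to points of $I_i$. So there is $T_0$ such that, for small $\eps$, all $\Phi$-orbits from the strip have $d_i>D+1$ from time $T_0$ on. From that time on, $D\Phi_t=\diag(e^t,1,e^{-t})$ in our frame. By compactness it is enough to prove that $\alpha(v^\sharp)>0$, where $\alpha=\Phi_{T_0}^*d\theta$.

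For $\eps=0$ the flow preserves $\theta$. Also $\partial_t=X_\eps$ on $A^+$, and $d\theta(X)=0$. Therefore
\[
\alpha(\bar v)=d\theta(\bar v)+O(\eps|\bar v|),\qquad
\alpha(\partial_t)=\eps\,a(\theta\circ\Phi_{T_0})=\eps\,a(\theta)+O(\eps^2).
\]
Using \eqref{e.G} and then $v=V+O(\eps)$, we obtain
\begin{align*}
\alpha(v^\sharp)&=\frac{a(\theta)}{a(\vartheta)}\,d\vartheta(\bar v)+\eps\,a(\theta)\tau+O(\eps|\bar v|+\eps^2)\\
&=\frac{a(\theta)}{a(\vartheta)}\,d\vartheta(\bar V)+\eps\Big(a(\theta)\tau_V+O\big(|d\vartheta|+|\bar V|+\eps\big)\Big),
\end{align*}
with constants independent of $\eps$. By (4), the first term is nonnegative. At the exceptional points $a\tau_V>0$, $d\vartheta=0$ and $\bar V=0$. So for small $\eps$ the bracket is positive on a fixed neighborhood of these points. Outside that neighborhood the first term has a positive lower bound, and the second is $O(\eps)$.
\end{proof}

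From now on $\eps$ is fixed and small. In particular, the lines of $\C$ make an angle at most $\eta$ with $U$, and their projections to $A^-$ make an angle at most $\eta$ with $\bar U$.

\subsection*{Step 3: closing up}
Let $R>D+3$ and let $L$ be large. On each geodesic $\partial H_i$ take the two points at distance $L/2$ from the point nearest the apex. Remove the two small half-planes bounded by the perpendiculars at these points, and glue the perpendiculars by the translation along $\partial H_i$. For large $L$ the removed half-planes have disjoint closures, and they miss the ball of radius $R$ about the apex and the other $H_j$.

Each cone becomes a complete surface with circles at infinity, in which $H_i$ has become a funnel bounded by a closed geodesic of length $L$. Let $Q$ be the union of the ball of radius $R$ and the parts $\{d_i\leq R\}$ of the funnels.

We embed $Q$ in a compact surface using right-angled polygons, in the spirit of \cite{Sc}. Along the circles at infinity remove small, closely spaced half-planes with disjoint closures, and cut along the common perpendiculars of consecutive ones. This leaves a compact surface containing $Q$, with right-angled geodesic boundary. To every second edge, of length $l$ say, attach a right-angled hexagon with alternate edges $l,1,1$, and glue its two unit edges together orientably. The remaining edges form closed geodesics.

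We now have one compact surface with geodesic boundary for each torus of $\partial N$. Group them as the tori are grouped by the components of $\Sigma$. Attach each group to a connected hyperbolic surface with matching boundary lengths and arbitrary positive genus. If the components of $\Sigma$ have genus at least some $g_1=g_1(N,R)$, we obtain in this way a closed hyperbolic cone surface $S$ which is $\Sigma$ with its holes filled by the apexes.

For $s\in\R/(L/\eps)\Z$, let $S_s$ be obtained by cutting $S$ along the circles $\{d_i=D+2\}$ and regluing, with the outer side turned by the time $\eps s$ map of $J_i$. The unit tangent bundles of the $S_s$, away from the apexes, form a bundle over the $s$-circle. On it consider the vector field equal to $\partial_s+X+\eps\rho(d_i)J_i$ over the annuli $\{0\leq d_i\leq D+2\}$, and to $\partial_s+X$ elsewhere. It is smooth: across a cut, the outer field $\partial_s$ is $\partial_s+\eps J_i$ in the inner coordinates.

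The funnels are rotationally symmetric, so the inner coordinates extend to $\{d_i\leq R\}$. This identifies a part of every $S_s$ with $Q$. Over the balls of radius $R$ our field is then $\partial_s+X_\eps$. For large $R$ these balls contain $B$ and the support of the delay. Replace there the sets $B$ by $N$, and $X_\eps$ by $Y$.

The result is a smooth flow $\phi$ on a closed $4$-manifold. This manifold fibers over the $s$-circle with fiber $M$, and $\phi$ maps fibers to fibers, preserving their volumes. Let $f$ be the return map to the fiber $s=0$. It is a volume preserving $C^\infty$ diffeomorphism of $M$. Below, $D\phi$ acts on the tangent spaces of the fibers.

\subsection*{Step 4: domination}
A \emph{passage} is a maximal orbit segment in the interior of $N$, prolonged by time $T_1$ after its exit. It may be infinite. Outside passages (a) applies. The time from the end of a passage to the start of the next tends to infinity with $R$, since the orbit must first leave the ball of radius $R$.

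Start with a line of $\C$ at a point outside passages. By (a), (2) and Lemma \ref{l.recover}, its forward images lie in $\C$ whenever they are outside passages. They are $C_1$-dominant on each passage, with $C_1$ independent of $R$. On an orbit segment of duration $T$ that meets $n$ passages, we therefore have
\[
\frac{\|D\phi_T|_{TM/\ell}\|}{\|D\phi_T|_\ell\|}\leq2(2C_1)^ne^{-T/2}.
\]
Fix $R$ so large that the right side is at most $C_2e^{-T/4}$ for a constant $C_2$.

If an orbit is outside passages at arbitrarily negative times, start a line at each of these times and take a limit. Otherwise the orbit stays in $N$ in the past, and (2) provides the line. Thus every orbit carries an invariant line satisfying the estimate. By Lemma \ref{l.quotient}, $f$ has a dominated splitting $E^{uu}\oplus E^{cs}$. We transport it, and the unstable leaves, to all fibers. Then $E^{uu}\subset\C$ outside passages and on $A^-$.

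\subsection*{Step 5: the unstable leaves}
The zeros of type $q$ are hyperbolic fixed points of $f$ of stable index $2$. We show that every unstable leaf meets one of their stable manifolds.

Let $\Gamma$ be the union of the unstable leaves whose whole $\phi$-orbit avoids the interior of $N$. It is compact and invariant. We claim that it is empty.

The compact pieces obtained by cutting $S_s$ along the circles $\{d_i=D+2\}$ do not depend on $s$. The part of $\Gamma$ over a piece projects to a closed subset of the piece, which misses the apexes. Along $\Gamma$ there is no delay, the vector field is $\partial_s+X+O(\eps)$ in the coordinates of the piece, and $E^{uu}\subset\C$. The vectors $X$ and $e_u$ project to nonzero orthogonal vectors on the surface. Since $\eps$ is small, the $C^1$ surface swept out by an unstable arc of $\Gamma$ projects by a local diffeomorphism. This also holds at the cutting circles, with the coordinates extended slightly.

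So the projection of $\Gamma$ to a piece is open as well as closed. If it is nonempty, it is the whole piece, and the same then holds for the adjacent pieces. Every component of $S$ contains an apex, so $\Gamma=\emptyset$.

Now suppose that an unstable leaf $\gamma$ misses the stable manifolds of the zeros of type $q$. Those of type $p$ are curves tangent to $E^{cs}$, so they meet $\gamma$ in a countable set. By (1), some arc of $\gamma$ is outside $N$ at some time. If it never entered the interior of $N$ afterwards, the $\omega$-limit set of an interior point of the arc would lie in $\Gamma$.

Hence the surface $\bigcup_t\phi_t(\gamma)$ meets the interior of $A^-$ in some fiber. It is transverse to the hypersurface formed by the copies of $A^-$, and the curve of intersection continues until it reaches the sides. The projection of this curve to $A^-$ is tangent to the projection of $E^{uu}$, so it crosses an entrance annulus at an angle at most $\eta$ with $\bar U$. By (5), it contains a point whose orbit converges to a zero of type $q$. This is a contradiction.

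\subsection*{Step 6: conclusion}
Lemma \ref{l.criterion} applies to $f$. At a zero of type $q$, the restriction of $Df$ to $E^{cs}$ is a homothety. As in \cite{NOR}, a small conservative rotation makes its eigenvalues non-real. There is also a fixed point of stable index $1$. So no diffeomorphism near the perturbed one has a nonzero uniformly contracted invariant bundle. By Lemma \ref{l.criterion}, some of these diffeomorphisms are $C^\infty$ and stably ergodic. \qed

\section{Proof of Theorems \ref{thm.seifert} and \ref{thm.general}}\label{s.main}

Let $M=N\cup(\Sigma\times S^1)$ be as in Theorem \ref{thm.general}, and orient $\Sigma$. Mark $N$ by taking for $F$ the circle factor, and for $K$ a class of positive degree that projects to the counterclockwise loop around the hole.

For a component $\Sigma_0$ of $\Sigma$, the sum of its classes $K$ equals $\nu F$ in $H_1(\Sigma_0\times S^1)$ for some integer $\nu$. Call
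\[
\delta=-\chi(\Sigma_0)-\nu
\]
the \emph{defect} of $\Sigma_0$. An oriented circle bundle with given boundary sections is determined by its base and by $\nu$. By the Poincar\'e--Hopf theorem, $\nu=-\chi(\Sigma_0)$ for $T^1\Sigma_0$. So Theorem \ref{thm.gluing} applies when all defects vanish and all genera are large. We have two ways of lowering a defect.

\begin{enumerate}
\item[(i)] Replace one class $K$ by $K+cF$, with $c\geq0$. This is again a marking, and $\delta$ decreases by $c$.

\item[(ii)] Suppose that $\Sigma_0$ has genus $g$ and that $\delta=4h-2$ with $1\leq h\leq g$. Remove an annulus that separates $\Sigma_0$ into a one-holed surface $\Sigma''$ of genus $h$ and a surface $\Sigma'$ of genus $g-h$. Reverse the orientation of $\Sigma''$, so that the loops around the two new holes are parallel as oriented curves. Over the annulus let $K$ be the constant section plus $(2h-1)F$. Add this copy of $\mathbb T^2\times[0,1]$ to $N$, with the basis $(K,F)$ at both ends and a fibration for which both classes have degree $1$. As a marked fibered manifold it does not depend on $h$.

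Now $\Sigma''$ has defect $0$. In passing from $\Sigma_0$ to $\Sigma'$, the number $-\chi$ decreases by $2h-1$ and $\nu$ increases by $2h-1$. So $\Sigma'$ also has defect $0$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm.general}]
Adding handles does not change $\nu$. So a component of genus $g$ has defect $2g$ plus a constant. Write $\delta=4h-2+c$ with $0\leq c\leq3$, and apply (i) and (ii) to each component. Only finitely many marked fibered manifolds arise, while $h$ and $g-h$ tend to infinity with $g$. Theorem \ref{thm.gluing} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.seifert}]
Since $p_i=1$ is allowed, we may assume $r\geq1$. Let $N$ consist of tubular neighborhoods of the $r$ given fibers, fibered by meridian discs so that $\deg F=p_i$. The complement is $\Sigma\times S^1$, with $\Sigma$ connected of genus $g$. Let $K_i^0$ be the constant sections on the boundary. The numbers $s_i=\deg K_i^0/p_i$ are the Seifert invariants of $M$, up to sign. By Eisenbud, Hirsch and Neumann \cite[Theorem 3.2]{EHN}, for $g\geq1$ a transverse foliation exists if and only if
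\[
\sum_i\lceil s_i\rceil\geq2-2g\qquad\text{and}\qquad\sum_i\lfloor s_i\rfloor\leq2g-2 .
\]
For circle bundles this is the Milnor--Wood inequality $|e|\leq2g-2$.

Reversing the orientation of $\Sigma$ changes the sign of every $s_i$, so we may assume $\sum s_i\leq0$. Put $K_i=K_i^0+(1-\lceil s_i\rceil)F$. Then $1\leq\deg K_i\leq p_i$, so there are finitely many possibilities for the marked manifold $N$. The defect is
\[
\delta=2g-2+\sum_i\lceil s_i\rceil,\qquad\text{so}\qquad0\leq\delta\leq2g-2+r .
\]

Let $g_1\geq1$ work in Theorem \ref{thm.gluing} for the finitely many marked manifolds obtained from these by (i) with $c\leq3$, followed by (ii). If $\delta>4g_1$, write $\delta=4h-2+c$ as before. Then $h\geq g_1$, and $g-h\geq g/2-r/4\geq g_1$ for large $g$, so Theorem \ref{thm.gluing} applies. If $\delta\leq4g_1$, use only (i), with $c=\delta$. This adds finitely many marked manifolds to the list, and Theorem \ref{thm.gluing} applies again for large $g$.
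\end{proof}

\section{New examples and final remarks}\label{s.final}

\subsection*{Circle bundles}
For large $g$, all $4g-3$ Euler numbers with $|e|\leq2g-2$ occur for manifolds with a stably ergodic diffeomorphism. By \cite{HPS,HP}, the theorem of \cite{NOR} reaches only the divisors of $2g-2$. For the other values the manifold has no partially hyperbolic diffeomorphism in any isotopy class, and hence no Anosov flow.

\subsection*{Graph manifolds}
Let $M$ be a closed orientable graph manifold whose Seifert pieces have orientable bases. Take for $N$ a neighborhood of the singular fibers and of the decomposing tori. On each torus the fibers of the two adjacent pieces are linearly independent, so some fibration gives both of them positive degree. By Theorem \ref{thm.general}, every choice of graph, gluing matrices and Seifert invariants is realized on a manifold with a stably ergodic diffeomorphism, as soon as the genera of the bases are large.

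\subsection*{Hyperbolic pieces}
Let $N$ be the exterior of any fibered knot, for instance a hyperbolic one. Glue $\Sigma\times S^1$ to it in any way in which the circle factor is not parallel to the boundary of a page. For $\Sigma$ of large genus, Theorem \ref{thm.general} gives a stably ergodic diffeomorphism on the resulting manifold.

\subsection*{What is not proved here}
All our examples are stably Bernoulli, by Theorem \ref{t.generic}. The statement one would like is that a Seifert manifold with hyperbolic base carries a stably ergodic diffeomorphism exactly when it has a foliation transverse to the fibers. Theorem \ref{thm.seifert} proves sufficiency in the orientable case when the genus is large, with no explicit bound. We do not prove necessity. Our method also does not reach small genus, because it needs large embedded balls around the apexes.

\end{document}
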